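\documentclass[12pt]{amsart}
\usepackage{amsmath,amscd,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem*{ques}{Question}
\theoremstyle{remark}
\newtheorem*{out}{Outline}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\WW}{\mathbb W}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\hSp}{\widehat{\mathbf{Sp}}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\hK}{\widehat{\mathcal K}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fT}{\mathfrak T}
\newcommand{\hM}{\widehat{\mathfrak M}}
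\newcommand{\hT}{\widehat{\mathfrak T}}
\newcommand{\Si}{\Sigma^\infty}
\newcommand{\Oi}{\Omega^\infty}
\DeclareMathOperator{\coAlg}{coAlg}
\DeclareMathOperator{\Co}{Co}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Recognizing suspension spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a $1$-connected spectrum is a suspension spectrum if and only if it has an $E_\infty$-coalgebra structure whose Frobenius at each prime is homotopic to the identity. No dimension bound, finiteness condition or coherence of the homotopies is required. We describe the moduli space of suspension structures in these terms, and we identify $1$-connected spaces with Frobenius-fixed coalgebras. An example shows that the criterion fails for spectra which are only connected.
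\end{abstract}
\maketitle

\section{Introduction}

The diagonal of a based space $X$ makes $\Si X$ into an $E_\infty$-coalgebra without counit. We call such an object simply a \emph{coalgebra}. The existence of this structure says nothing about a spectrum, because the zero comultiplication is always available. However, the diagonal of a space has a further property. For each prime $p$, any spectrum $E$ has a \emph{Tate diagonal}
$$\tau_p\colon E\to T_p(E):=(E^{\wedge p})^{tC_p},$$
and a coalgebra structure supplies a second map
$$d_p\colon E\to (E^{\wedge p})^{hC_p}\to T_p(E).$$
For a suspension spectrum the two are homotopic.

\begin{ques}
Does this property characterize suspension spectra? How much of the moduli space of suspension structures does it determine?
\end{ques}

Klein \cite[Th.\ A]{Kl} proved that an $r$-connected spectrum $E$ of dimension at most $3r+2$, with $r\ge1$, is a suspension spectrum exactly when a class $\delta_E$ vanishes. That class is the obstruction to lifting $\tau_2$ to $(E\wedge E)^{hC_2}$ (see \cite[\S10]{Kl} and \cite{Ne}). He suggested that coalgebra structures should govern the problem outside this metastable range (\cite[\S9]{Kl}, \cite[Appendix]{KP}).

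Our first result covers all dimensions. For $E$ bounded below, $\tau_p$ identifies $T_p(E)$ with the $p$-completion $E_p$. Hence $d_p$ determines a self map $\varphi_p$ of $E_p$, called the \emph{Frobenius}.

\begin{bigthm}[Existence]\label{A}
For a $1$-connected spectrum $E$, the following are equivalent.
\begin{enumerate}
\item $E$ has the homotopy type of a suspension spectrum.
\item $E$ has a coalgebra structure such that $d_p$ and $\tau_p$ are homotopic as maps of spectra, for every prime $p$.
\item $E$ has a coalgebra structure such that $\varphi_p$ induces the identity on $H_*(E;\Z/p^r)$, for every prime $p$ and every $r\ge1$.
\end{enumerate}
\end{bigthm}

Two other criteria are known in all dimensions. That of Blomquist and Harper \cite{BH} asks for a coaction of the comonad $\Si\Oi$. That of Heuts \cite{He} asks for a Tate coalgebra structure. This is a coalgebra structure together with, for every $n\ge2$, a homotopy to an inductively defined map $E\to (E^{\wedge n})^{t\Sigma_n}$, and coherence data tying this homotopy to the earlier stages. Theorem \ref{A} says that the existence problem needs neither the inductively defined maps nor the coherence data. A condition on homology suffices. The proof alters the given coalgebra structure while keeping its underlying spectrum.

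\medskip
Next let $\fM_E$ be Klein's moduli space of suspension structures on $E$, and put $\Theta_E=\pi_0(\fM_E)$. By the plus construction \cite[\S\S2, 5]{Kl}, $\fM_E$ is the space of $1$-connected based spaces $X$ equipped with an equivalence $\Si X\simeq E$. Similarly, let $\fM_{E,p}$ be the space of $1$-connected $p$-complete based spaces $Y$ equipped with an equivalence $(\Si Y)_p\simeq E_p$. Put $\hM_E=\prod_p\fM_{E,p}$.

Let $\fT_E$ be the space of coalgebra structures on $E$ equipped with one homotopy $d_p\simeq\tau_p$ for each prime. Write $\mathcal L$ for the free loop space.

\begin{bigthm}[Enumeration]\label{B}
Let $E$ be $1$-connected. The natural map $\fM_E\to\fT_E$ has a retraction $\rho$, and there is a cartesian square
$$\begin{CD}
\fT_E @>>> \mathcal L\hM_E\\
@V\rho VV @VV\mathrm{ev}V\\
\fM_E @>>> \hM_E .
\end{CD}$$
In particular, $\Theta_E$ is a retract of $\pi_0(\fT_E)$. The preimage of $x\in\Theta_E$ is the set of orbits of $\pi_1(\fM_E,x)$ acting by conjugation on $\pi_1(\hM_E,x)$.
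\end{bigthm}

To remove the free loop space one has to trivialize the Frobenius coherently. Nikolaus \cite[Th.\ 1.3]{Ni} has refined $\varphi_p$ to an action of the monoidal category $B\mathbb N$ on bounded below $p$-complete coalgebras. Where $\varphi_p$ is invertible, this is an action of the circle $\TT$. A \emph{Frobenius-fixed coalgebra} is a bounded below coalgebra with invertible Frobenius maps, together with a $\TT$-homotopy fixed point structure on each of its $p$-completions.

\begin{bigthm}[Recognition]\label{C}
The functor $\Si$ is an equivalence from the $\infty$-category of $1$-connected based spaces to that of $1$-connected Frobenius-fixed coalgebras. In particular, $\fM_E$ is the space of Frobenius-fixed coalgebra structures on $E$.
\end{bigthm}

Yuan \cite[Th.\ C]{Yu}, working with Spanier--Whitehead duals, proved full faithfulness for finite complexes. He left the essential image open. Theorem \ref{C} determines the image in the coalgebra setting and has no finiteness hypothesis.

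\medskip
Our last result concerns the hypotheses of Theorem \ref{A}. No fixed value of $r$ suffices in condition (3), and the connectivity assumption cannot be lowered.

\begin{bigthm}[Sharpness]\label{D}
\textup{(a)} Fix a prime $p$ and $r\ge1$. There is a $1$-connected coalgebra of finite type whose underlying spectrum is not a suspension spectrum, although $\varphi_\ell\simeq1$ for all $\ell\ne p$ and $\varphi_p$ induces the identity on homology mod $p^r$.

\textup{(b)} There is a $0$-connected spectrum which satisfies condition \textup{(2)} of Theorem \ref{A} and is not a suspension spectrum.
\end{bigthm}

\subsection*{Remarks}
Our $p$-adic input is the work of Bachmann and Burklund \cite{BB} and of Riedel \cite{Ri}, which extends Mandell's theorem \cite{M1}. Descent along the spherical Witt vectors is an idea of Mandell, Nikolaus and Yuan (see \cite[\S1]{Yu}). The free loop space and the retraction in Theorem \ref{B} have antecedents in Mandell's study of maps between cochain algebras of finite type \cite{M1,M2}. Integral models of a different kind, for spaces of finite type, are given in \cite{An,Ho}.

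The program behind Theorem \ref{C} is due to Nikolaus. In \cite{Ni} he announces joint work with Riedel extending the theorems of Yuan and Mandell beyond the finite case, and that work may overlap with Theorem \ref{C}. The other three theorems do not use the circle action.

\begin{out}
Conventions are fixed in \S2. In \S3 we build a space from a coalgebra and realizations of its completions. In \S4 we classify the relevant $p$-complete coalgebras. Theorems \ref{A}--\ref{D} are proved in \S\S5--8, and \S9 lists two open problems.
\end{out}

\section{Preliminaries}

\subsection*{Spaces and spectra}
We work with $\infty$-categories, enlarging the universe when we form quotients or $\Ind$-categories. Let $\cS$ be the category of $1$-connected based spaces, and let $\cS_p\subset\cS$ consist of the $p$-complete ones. Let $\Sp$ be the category of \emph{bounded below} spectra. It contains the category $\Sp_p$ of $p$-complete objects, and the category $\hSp$ of objects $F$ for which $F\to\widehat F:=\prod_pF_p$ is an equivalence.

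In $\Sp_p$ and $\hSp$, smash products, colimits and suspension spectra are tacitly completed. A $1$-connected object of $\hSp$ is the same as a family of $1$-connected objects of the $\Sp_p$. Mod $p$ homology detects equivalences in $\Sp_p$. A spectrum is \emph{$c$-connective} if its homotopy vanishes below degree $c$.

\subsection*{Coalgebras}
For a symmetric monoidal category $\cV$, let $\coAlg(\cV)$ be the category of non-counital commutative coalgebras in $\cV$. This construction preserves limits in $\cV$. If $\cV\to\cV'$ is fully faithful and symmetric monoidal, then $\coAlg(\cV)$ is the full subcategory of $\coAlg(\cV')$ on the coalgebras whose underlying object comes from $\cV$. When $\cV$ is stable, adjoining the unit identifies coalgebras with coaugmented counital coalgebras \cite[5.4.4.10]{HA}. Finite products of counital coalgebras are smash products.

\subsection*{The Tate diagonal}
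We use the following facts from \cite[\S\S I.2--3, III.1, III.3]{NS}. The functor $(-)^{tC_p}$ kills induced spectra, and on bounded below spectra it is insensitive to $p$-completion. The transformation $\tau_p$ is lax symmetric monoidal. For $F\in\Sp$ it exhibits $T_p(F)$ as $F_p$ \cite[III.1.7]{NS}.

\begin{lem}\label{natural}
On $\Si X$ there is a homotopy $d_p\simeq\tau_p$, natural in the based space $X$.
\end{lem}

\begin{proof}
By the Yoneda lemma, a natural transformation from $\Si$ to a reduced functor is determined by its value at $S^0$. Both values are the unit of $(S^0)^{tC_p}$.
\end{proof}

This defines the map $\fM_E\to\fT_E$.

\subsection*{Limits}
Call a tower or a cosimplicial object in $\cV$ \emph{good} if it has a limit which is preserved by $Z\wedge-$ for every $Z\in\cV$.

\begin{lem}\label{limits}
A tower or cosimplicial object of coalgebras, counital or not, whose underlying diagram is good has a limit. The forgetful functor preserves this limit.
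\end{lem}

\begin{proof}
The opposite of the indexing category is sifted. So good diagrams include the constant ones and are closed under levelwise smash product, and $\lim$ is symmetric monoidal on them. The adjunction between the constant diagram functor and $\lim$ therefore passes to coalgebras.
\end{proof}

For example, suppose $F\to\{F_N\}$ is a map to a tower, that the cofibers are uniformly bounded below, and that their homology is pro-zero in each degree. By the Atiyah--Hirzebruch spectral sequence, the tower is good with limit $F$. Since completion preserves limits, it takes good diagrams in $\Sp$ to good diagrams in $\Sp_p$.

A \emph{Postnikov limit} in $\cS$ will mean either the fiber of a map $X\to K(\pi,n+1)$ with $n\ge2$, or the limit of a tower whose maps have connectivity tending to infinity. Completion $\cS\to\cS_p$ preserves Postnikov limits \cite{BK}.

\begin{cor}\label{postnikov}
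The functors $\Si$ from $\cS$ to $\coAlg(\Sp)$ and to $\coAlg(\Sp_p)$ preserve Postnikov limits.
\end{cor}

\begin{proof}
Towers are covered by the example. The fiber $X'$ of $X\to K$ is the totalization of the cobar construction $X\times K^\bullet$, and the same formula computes fibers of counital coalgebras. The $s$-th layer in the Tot tower of $\Si_+(X\times K^\bullet)$ is $\Omega^s\Si(X_+\wedge K^{\wedge s})$. Its connectivity tends to infinity, so the diagram is good. The limit is $\Si_+X'$ by the Eilenberg--Moore theorem.
\end{proof}

\section{An arithmetic square}

The usual arithmetic square is awkward for coalgebras which are not of finite type. We replace rationalization by a Verdier quotient.

\subsection*{Negligible spectra}
Call $I\in\Sp$ \emph{negligible} if each $\pi_n(I)$ is killed by a positive integer, which may depend on $n$. It is equivalent to ask this of each $H_n(I)$. Negligible spectra are both complete and torsion. They form a thick ideal $\mathcal I$ in $\Sp$ and in $\hSp$. Put
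$$\cK=\Sp/\mathcal I,\qquad \hK=\hSp/\mathcal I .$$
These categories are stable and symmetric monoidal \cite[I.3.6]{NS}. They are $\Q$-linear, since $F/n$ is always negligible. By \cite[I.3.3]{NS} there is a fibration sequence of spectra
\begin{equation}\label{verdier}
\colim_{I\in\mathcal I_{/F}}\map(Z,I)\to\map(Z,F)\to\map_{\cK}(Z,F)
\end{equation}
in which the colimit is filtered. The same holds for $\hK$.

\begin{lem}\label{square}
The symmetric monoidal functor $\Sp\to\hSp\times_{\hK}\cK$ is fully faithful.
\end{lem}

\begin{proof}
For negligible $I$ we have $\map(\widehat Z,I)\simeq\map(Z,I)$. Since the fiber of $F\to\widehat F$ is rational, we also have $\map(I,F)\simeq\map(I,\widehat F)$. So completion does not change the first term of \eqref{verdier}.
\end{proof}

\begin{lem}\label{products}
Suppose $F_m$ is $c_m$-connective and $c_m\to\infty$. Then $\bigvee_mF_m\simeq\prod_mF_m$ is also the product of the $F_m$ in $\cK$. The same holds for complete spectra in $\hK$.
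\end{lem}

\begin{proof}
Let $F$ be $c$-connective. We claim that any map $I\to F$ from a negligible spectrum factors through a $(c-1)$-connective negligible spectrum. Choose $n>0$ killing the identity of the truncation $I_{<c}$. Then $n\colon I\to I$ lifts to $I_{\ge c}$. Hence $I\to F$ factors through the pullback of
$$I_{\ge c}\longrightarrow F\overset{n}{\longleftarrow}F .$$
This pullback is an extension of $I_{\ge c}$ by $\Sigma^{-1}F/n$, which proves the claim.

It follows that the $(c_m-1)$-connective objects form a filtered cofinal subcategory $\mathcal J_m$ of $\mathcal I_{/F_m}$. Taking products gives a functor $\prod_m\mathcal J_m\to\mathcal I_{/\prod F_m}$. Its comma categories are products of filtered categories, so it is cofinal. Products of abelian groups distribute over filtered colimits. Thus the first term of \eqref{verdier} preserves this product, and so does the third.
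\end{proof}

\begin{prop}\label{cofree}
Let $V$ be a $1$-connected spectrum and put $B=\Si\Oi V$. For every coalgebra $A$ in $\Sp$, the counit $B\to V$ induces a cartesian square
$$\begin{CD}
\Map_{\coAlg}(A,B)@>>>\Map(A,V)\\
@VVV @VVV\\
\Map_{\coAlg}(\widehat A,\widehat B)@>>>\Map(\widehat A,\widehat V).
\end{CD}$$
\end{prop}

\begin{proof}
By Lemma \ref{square} it suffices to show that $B$ becomes the cofree coalgebra on $V$ in both $\cK$ and $\hK$. Consider the equivariant maps $b_m\colon B\to B^{\wedge m}\to V^{\wedge m}$. By the dual of the criterion for free algebras \cite[3.1.3.2]{HA}, we must show that in each of these categories they exhibit
\begin{equation}\label{formula}
Z\wedge B\simeq\prod_{m\ge1}(Z\wedge V^{\wedge m})^{h\Sigma_m}
\end{equation}
for every object $Z$.

Write $D_m(V)=(V^{\wedge m})_{h\Sigma_m}$. The projection followed by the transfer is the sum of the elements of $\Sigma_m$. The composite in the other order is multiplication by $m!$ on homology, so it is invertible in $\cK$. Thus in $\cK$ the transfer identifies $D_m(V)$ with the image of the averaging idempotent. By $\Q$-linearity this image is the homotopy fixed point object, and it remains so after smashing with $Z$ or completing. By Lemma \ref{products}, the $b_m$ now define a map $\beta\colon B\to\prod_mD_m(V)$ in $\cK$. The same lemma shows that \eqref{formula} holds in both categories once $\beta$ is an equivalence.

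Let $S_m$ be the $m$-th stage of the Goodwillie tower of $\Si\Oi$. Its layer is $D_m$, and the connectivity of $B\to S_m(V)$ tends to infinity (\cite{AK}, \cite[\S3]{Kl}). The map $b_m$ factors naturally and equivariantly through $S_m(V)$. By the classification of homogeneous functors \cite{Go}, the resulting transformation $D_m(V)\to V^{\wedge m}$ is an integer multiple of the transfer. To see that the integer is nonzero, take $V=\Sigma^2H\Q$. Then $\pi_{2m}S_{m-1}(V)=0$, while $b_m$ is nonzero on $\pi_{2m}$ because $H^*(K(\Q,2);\Q)$ is polynomial.

By induction, $S_m(V)\to\prod_{j\le m}D_j(V)$ is an equivalence in $\cK$. Now $\pi_n$ is a homological functor from $\cK$ to abelian groups modulo those of bounded exponent, and these functors jointly detect equivalences. Taking $m$ large compared with $n$ shows that each of them inverts $\beta$.
\end{proof}

\subsection*{Gluing}
Suppose that for each prime we are given a factorization
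$$\cS_p\overset{\Phi_p}\longrightarrow\cD_p\overset{U_p}\longrightarrow\coAlg(\Sp_p)$$
of $\Si$ with the following properties.
\begin{itemize}
\item[(i)] $U_p$ is conservative and takes $1$-connected values.
\item[(ii)] The composite $\cS\to\cS_p\to\cD_p$ preserves Postnikov limits.
\item[(iii)] For $P\in\cD_p$ and $1$-connected $V\in\Sp_p$, the natural map from $\Map(P,\Phi_p\Oi V)$ to the space of spectrum maps $U_pP\to V$ is an equivalence.
\end{itemize}
Let $\mathcal P$ be the category of $1$-connected coalgebras $A$ in $\Sp$ equipped with a lift of each $A_p$ to $\cD_p$.

\begin{thm}\label{gluing}
The induced functor $\Phi\colon\cS\to\mathcal P$ is an equivalence.
\end{thm}

\begin{proof}
Let $U\colon\mathcal P\to\Sp$ be the underlying spectrum functor. It is conservative by (i). By (ii) and Corollary \ref{postnikov}, $\Phi$ preserves Postnikov limits. For $1$-connected $V$ we have $(\Oi V)_p\simeq\Oi(V_p)$, so (iii) and Proposition \ref{cofree} give
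\begin{equation}\label{adjoint}
\Map_{\mathcal P}(P,\Phi\Oi V)\simeq\Map(UP,V).
\end{equation}
Hence $\Map(X,X')\to\Map(\Phi X,\Phi X')$ is an equivalence when $X'$ is an Eilenberg--Mac\,Lane space. Induction up the Postnikov tower of $X'$ shows that $\Phi$ is fully faithful.

Now fix $P\in\mathcal P$. Suppose given $f\colon P\to\Phi X$ such that the cofiber $Q$ of $Uf$ is $n$-connected. For $n=2$ we may take $X=*$. Put $\pi=\pi_{n+1}(Q)$. The composite $\Si X\to Q\to\Sigma^{n+1}H\pi$ is adjoint to a map $X\to K(\pi,n+1)$, whose fiber we call $X'$. This composite has a preferred null homotopy on $UP$. By \eqref{adjoint}, the null homotopy determines a lift $f'\colon P\to\Phi X'$.

If $Q'$ is the cofiber of $Uf'$, there is a cofibration sequence
$$Q'\to Q\to\Si(X/X').$$
By the Serre spectral sequence, $H_i(X,X')$ vanishes for $i\le n$ and for $i=n+2$, and equals $\pi$ for $i=n+1$. By the choice of lift, $H_{n+1}(Q)\to H_{n+1}(X,X')$ is an isomorphism. So $Q'$ is $(n+1)$-connected. Iterating and passing to the limit, we obtain a map $P\to\Phi X_\infty$ which $U$ takes to an equivalence.
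\end{proof}

The three properties hold when $\cD_p=\cS_p$. This gives

\begin{cor}\label{fracture}
The category $\cS$ is equivalent to the category of $1$-connected coalgebras $A$ equipped with spaces $Y_p\in\cS_p$ and coalgebra equivalences $\Si Y_p\simeq A_p$, one for each prime.
\end{cor}

\section{Coalgebras at a prime}

Fix $p$, and drop it from $\tau_p$, $d_p$ and $\varphi_p$. Everything in this section is $p$-complete.

\subsection*{Spherical Witt vectors}
Let $k=\overline{\F}_p$, and let $W$ be its ring of spherical Witt vectors \cite[5.2.7]{Ell}. This is a connective $E_\infty$-ring whose mod $p$ homology is $k$, concentrated in degree zero. Its $\pi_0$ is the ring $W(k)$ of Witt vectors. Any lift to $W(k)$ of an $\F_p$-basis $J$ of $k$ gives an equivalence $\Si J_+\simeq W$.

Let $\Mod_W$ be the category of $W$-modules in $\Sp_p$. For $M\in\Mod_W$ put $T^W(M)=(M^{\wedge_Wp})^{tC_p}$, and let $\tau_M$ be the composite $M\to T_p(M)\to T^W(M)$. This map is natural in $M$, but it is not $W$-linear. For $F\in\Sp_p$, let $\iota\colon F\to W\wedge F$ be the unit. Let
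$$\kappa_F\colon W\wedge F\to T^W(W\wedge F)=(W\wedge F^{\wedge p})^{tC_p}$$
be the $W$-linear extension of $\tau_{W\wedge F}\circ\iota$.

\begin{lem}\label{kappa}
The map $\kappa_F$ is an equivalence. There is an $E_\infty$-ring automorphism $\sigma$ of $W$, inducing $x\mapsto x^p$ on $k$, such that
$$\tau_{W\wedge F}\simeq\kappa_F\circ(\sigma\wedge1).$$
\end{lem}

\begin{proof}
The diagonal $J_+\wedge F^{\wedge p}\to(J_+\wedge F)^{\wedge p}$ has induced cofiber, so it is an equivalence on Tate constructions. Its composite with $\kappa_F$ agrees on each summand with the Tate diagonal of $J_+\wedge F$, which is an equivalence.

For $F=S^0$, both $\kappa_F$ and $\tau_W$ are $E_\infty$-ring maps $W\to W^{tC_p}$. Put $\sigma=\kappa_{S^0}^{-1}\tau_W$. The corresponding two maps for $Hk$ induce the identity and the $p$-th power on $\pi_0=k$ \cite[IV.1.2]{NS}. So $\sigma$ induces the $p$-th power on $k$ and is an automorphism. The formula follows because $\tau$ is lax monoidal.
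\end{proof}

On $k$, the map $\sigma-1$ is surjective with kernel $\F_p$. Letting $\Z$ act through $\sigma$, we get
\begin{equation}\label{descent}
F\simeq(W\wedge F)^{h\Z}.
\end{equation}
So base change $\Sp_p\to(\Mod_W)^{h\Z}$ is fully faithful. Choose $t\in W(k)$ with $\sigma(t)=t+1$. The classes of $1$ and $t$ in $k$ are linearly independent over $\F_p$. We may therefore choose a map of spectra
$$\lambda\colon W\to S^0\qquad\text{with}\qquad\lambda(1)=1,\quad\lambda(t)=0.$$

\subsection*{Realization over $W$}
A coalgebra $M$ in $\Mod_W$ has a $W$-linear map $d\colon M\to T^W(M)$, and the same is true over $Hk$. For an $Hk$-module $V$, Bachmann and Burklund construct a natural projection from $\pi_i\big((V^{\wedge_kp})^{tC_p}\big)$ to the Frobenius twist $k\otimes_{\mathrm{Fr}}\pi_iV$. If $V$ is a coalgebra, composing with $d$ gives an operator $\mathfrak F\colon\pi_iV\to k\otimes_{\mathrm{Fr}}\pi_iV$. They call $\pi_iV$ \emph{solvable} if it is spanned by the elements $v$ with $\mathfrak F(v)=1\otimes v$.

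\begin{thm}[Bachmann--Burklund, Riedel]\label{BBR}
The functor $\cS_p\to\coAlg(\Mod_W)$ given by $Y\mapsto W\wedge\Si Y$ is fully faithful. A $1$-connected coalgebra $M$ lies in its essential image if and only if every $\pi_i(Hk\wedge_WM)$ is solvable.
\end{thm}

Over $Hk$, and in counital form, this is \cite[Ths.\ 1.2, 1.3]{BB}. It lifts to $W$ by \cite[Th.\ A]{Ri}, which says that for connected $Y$ the space of maps from a connective coalgebra to $W\wedge\Si_+Y$ is unchanged by base change to $Hk$. Coaugmentations correspond to basepoints by full faithfulness.

\begin{cor}\label{solvable}
Let $F\in\Sp_p$ be $1$-connected. Suppose $W\wedge F$ has a $W$-coalgebra structure with $d\simeq\kappa_F\circ(1\wedge f)$, where $f\colon F\to F$ induces the identity on mod $p$ homology. Then this coalgebra comes from $\cS_p$.
\end{cor}

\begin{proof}
Both the source and the target of $\mathfrak F$ are identified with $k\otimes H_i(F;\F_p)$. By hypothesis, $\mathfrak F$ is the operator obtained by using $\kappa_F$ in place of $d$. That operator is natural in $F\in\Sp_p$. Maps to $\Sigma^iH\F_p$ separate homology classes, so it is multiplication by a scalar $c\in k$ independent of $F$. We have $c\ne0$, since the chains on $S^i$ are solvable. The equation $cx=x^p$ has a nonzero root in $k$, and solvability follows.
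\end{proof}

\subsection*{Descent}
Let $\cA_p$ be the category of $1$-connected coalgebras in $\Sp_p$ whose Frobenius induces the identity on mod $p$ homology.

\begin{prop}\label{classification}
The category $\cA_p$ is equivalent to the full subcategory of $\Fun(B\Z,\cS_p)$ on the pairs $(Y,\psi)$ for which $\psi$ induces the identity on mod $p$ homology. The coalgebra $\Si Y$ corresponds to $(Y,1)$.

If $A$ corresponds to $(Y,\psi)$, there is a natural equivalence of $W$-coalgebras
$$g\colon W\wedge\Si Y\to W\wedge A$$
which is equivariant for $\sigma\wedge\psi$ and $\sigma\wedge1$. As maps of spectra,
\begin{equation}\label{conjugate}
g\circ(1\wedge\psi)\simeq(1\wedge\varphi)\circ g .
\end{equation}
On mod $p$ homology, $g$ is $1\otimes g_0$ for a natural isomorphism $g_0\colon\widetilde H_*(Y;\F_p)\to H_*(A;\F_p)$. The map $(\lambda\wedge1)\circ g\circ\iota\colon\Si Y\to A$ is an equivalence of spectra.
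\end{prop}

\begin{proof}
By \eqref{descent} and Theorem \ref{BBR}, both $\coAlg(\Sp_p)$ and $\Fun(B\Z,\cS_p)$ embed fully faithfully in $\coAlg(\Mod_W)^{h\Z}$. Suppose $g$ is an equivalence between the images of some $(Y,\psi)$ and some $A$. As a map of $W$-coalgebras, $g$ commutes with $\tau^{-1}d$. By Lemmas \ref{natural} and \ref{kappa}, this says that $g(\sigma^{-1}\wedge1)\simeq(\sigma^{-1}\wedge\varphi)g$. Together with $g(\sigma\wedge\psi)\simeq(\sigma\wedge1)g$, it gives \eqref{conjugate}. So $\psi$ is the identity on mod $p$ homology if and only if $\varphi$ is.

Every $A\in\cA_p$ comes from a pair, by Corollary \ref{solvable}. Conversely, let $(Y,\psi)$ be as in the statement and put $A=(W\wedge\Si Y)^{h\Z}$. The action on $k\otimes\widetilde H_*(Y;\F_p)$ is $\sigma\otimes1$. Hence $H_*(A;\F_p)=\widetilde H_*(Y;\F_p)$, and $W\wedge A\to W\wedge\Si Y$ is an equivariant equivalence. By full faithfulness $A$ inherits a coalgebra structure.

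Finally, $g_*$ commutes with $\sigma\otimes1$, so it restricts to an isomorphism $g_0$ on invariants. Since $\lambda(1)=1$, the map $(\lambda\wedge1)g\iota$ induces $g_0$.
\end{proof}

\section{Proof of Theorem \ref{A}}

Lemma \ref{natural} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is clear. Under (3), Proposition \ref{classification} presents each completion of the coalgebra as a twisted form of a suspension spectrum. We will undo the twist in $\hK$ and then glue.

\subsection*{A polynomial ring}
Let $\WW$ be the product of the rings $W$ over all primes. It is a commutative algebra in $\hSp$. We keep the names $\sigma$, $t$ and $\lambda$ for the products.

Given a commutative algebra $R$ in $\Ind(\cV)$, write $\cV_R$ for the symmetric monoidal category of $R$-modules of the form $R\wedge F$ with $F\in\cV$. It is functorial in the pair $(\cV,R)$.

Now let $R$ be the free commutative algebra in $\Ind(\hK)$ on one generator $t$ of degree zero. By $\Q$-linearity,
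$$[F,R\wedge F']=\Q[t]\otimes[F,F']\qquad\text{for }F,F'\in\hK.$$
Let $\Z$ act on $R$ by $\sigma(t)=t+1$. Equivariance for the group $\Z$ amounts to a single homotopy, so $t\in\pi_0\WW$ defines an equivariant algebra map $R\to\WW$. Consider the base change functors
\begin{equation}\label{chain}
\hK\to(\hK_R)^{h\Z}\to(\hK_{\WW})^{h\Z}.
\end{equation}
The first is fully faithful, because $\sigma-1$ is surjective on $\Q[t]$ with kernel $\Q$. The composite is fully faithful by \eqref{descent}. The advantage of $R$ over $\WW$ is that it has an algebra map to the unit, given by $t=0$.

\subsection*{Step 1}
Let $A$ be a coalgebra with underlying spectrum $E$ which satisfies (3). Let $\varphi$ be the self map $\prod_p\varphi_p$ of $\widehat E$. We claim that $(\varphi-1)^2=0$ in $\hK$.

The fiber of $E\to H\Z\wedge E$ is negligible. So it is enough to show that $\mu=\varphi_p-1$ has square zero on $M=(H\Z\wedge E)_p$ for each $p$. Work in the derived category of $\Z$. The complex $M$ is functorially the completion of its torsion part $M'=\colim_r\Sigma^{-1}M/p^r$. A map $\Sigma^i\Z/p^j\to M'$ is an element of $H_{i+1}(E;\Z/p^j)$, so $\mu$ kills it.

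Each $M/p^r$ is a sum of objects $\Sigma^i\Z/p^j$, since groups of bounded exponent are sums of cyclic groups. The telescope therefore gives a cofibration sequence $P\to M'\to\Sigma P$ in which $P$ is such a sum. As $\mu$ kills the first map, it factors through a map $\Sigma P\to M'$. It kills that map as well, so $\mu^2=0$.

\subsection*{Step 2}
Apply Proposition \ref{classification} at every prime. We obtain spaces $Y_p$, a coalgebra $B=\prod_p\Si Y_p$ in $\hSp$ with an automorphism $\psi$, and an equivariant equivalence of coalgebras $g\colon\WW\wedge B\to\WW\wedge\widehat A$. We also obtain an equivalence of spectra
$$v=(\lambda\wedge1)\circ g\circ\iota\colon B\to\widehat E.$$
We claim that in $\hK$ the map $v$ underlies an equivalence of coalgebras $u\colon B\to\widehat A$.

Put $\nu=\psi-1$. By \eqref{conjugate} and Step 1, $1\wedge\nu^2$ vanishes on $\WW\wedge B$ in $\hK$. Since $\lambda$ retracts $\WW$ onto the unit, $\nu^2=0$ in $\hK$. Hence $\theta=1-t\nu$ is an $R$-linear automorphism of $R\wedge B$, with inverse $1+t\nu$. From
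$$(1+\nu)\big(1-(t+1)\nu\big)=1-t\nu$$
we get $(\sigma\wedge\psi)\theta\simeq\theta(\sigma\wedge1)$. So the object $(R\wedge B,\sigma\wedge\psi)$ lies in the essential image of the first functor in \eqref{chain}.

The second functor is fully faithful on that image. Consequently $g$ lifts to an equivariant equivalence of $R$-coalgebras
$$g_R\colon R\wedge B\to R\wedge\widehat A.$$
Let $u\colon B\to\widehat A$ be the equivalence of coalgebras in $\hK$ obtained by setting $t=0$.

The module map $g_R\theta$ commutes with $\sigma\wedge1$, so it is independent of $t$ and equals $1\wedge u$. Thus $g_R=(1\wedge u)(1+t\nu)$. It follows that
$$g\circ\iota=1\wedge u+t\wedge u\nu\colon B\to\WW\wedge\widehat E$$
in $\hK$. Applying $\lambda\wedge1$ gives $v=u$, as claimed.

\subsection*{Completion of the proof}
The triple $(B,A,u)$ is a coalgebra in $\hSp\times_{\hK}\cK$. By Step 2, $v$ identifies its underlying object with the image of $E$. By Lemma \ref{square} it is a coalgebra $A'$ in $\Sp$, with underlying spectrum $E$ and with $A'_p\simeq\Si Y_p$ as coalgebras. Corollary \ref{fracture} now provides a space $X$ with $\Si X\simeq A'$. This proves (3)$\Rightarrow$(1). \qed

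\section{Proof of Theorem \ref{B}}

\subsection*{Step 1}
Fix a prime. Let $\fT^W$ be the space of $W$-coalgebra structures on $W\wedge E_p$ equipped with a $W$-linear homotopy $d\simeq\kappa_{E_p}$. Lemma \ref{natural} and base change give a map $\fM_{E,p}\to\fT^W$.

\begin{lem}\label{overW}
This map is an equivalence.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the category of pairs $(M,d)$ in which $M\in\Mod_W$ and $d\colon M\to T^W(M)$ is $W$-linear. We first show that the functor
$$K\colon\Sp_p\to\mathcal N,\qquad K(F)=(W\wedge F,\kappa_F),$$
is fully faithful. A map $K(F)\to(M,d)$ is a $W$-linear map $f$ with a homotopy $df\simeq T^W(f)\kappa_F$. By naturality of $\tau$, the right side restricts on $F$ to $\tau_Mf\iota$. So maps $K(F)\to(M,d)$ are the same as maps from $F$ to the equalizer of $d$ and $\tau_M$.

For $(M,d)=K(F')$, Lemma \ref{kappa} and \eqref{descent} identify this equalizer with $\iota\colon F'\to W\wedge F'$. Thus $K$ induces a self map of $\Map(F,F')$ over $\Map(F,W\wedge F')$. Since $\iota$ has a retraction, this self map is homotopic to the identity.

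Lemma \ref{natural} gives a commutative square
$$\begin{CD}
\cS_p@>>>\coAlg(\Mod_W)\\
@V\Si VV @VVV\\
\{F\in\Sp_p:\ F\text{ is $1$-connected}\}@>K>>\mathcal N
\end{CD}$$
whose horizontal functors are fully faithful. It is cartesian by Corollary \ref{solvable}. Now pass to maximal subgroupoids and take vertical fibers over $E_p$.
\end{proof}

Let $\hT^{\WW}$ be the product of the spaces $\fT^W$ over all primes. Let $\hT$ be defined like $\fT_E$, using coalgebra structures on $\widehat E$ in $\hSp$. The construction of $\fT^W$ is functorial in the ring $W$. By \eqref{descent}, both the space of coalgebra structures and the space of maps from $E_p$ to the Tate construction satisfy descent. Hence $\hT\simeq(\hT^{\WW})^{h\Z}$.

The equivalence $\hM_E\to\hT^{\WW}$ of Lemma \ref{overW} factors through the natural map $s\colon\hM_E\to\hT$. It is therefore equivariant for the trivial action on its source, and
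$$\hT\simeq(\hM_E)^{h\Z}=\mathcal L\hM_E .$$
Let $e\colon\hT\to\hM_E$ correspond to evaluation of loops. Then $es\simeq1$.

\subsection*{Step 2}
Write $\Co(\cV)$ for the space of coalgebra structures on the image of $E$ in $\cV$. Let $q\colon\hT\to\Co(\hK)$ be the forgetful map. We claim that $q\simeq qse$.

There is a commutative diagram
$$\begin{CD}
\hT@>\simeq>>(\hT^{\WW})^{h\Z}@<\simeq<<\mathcal L\hM_E\\
@VqVV @VVV @VVV\\
\Co(\hK)@>\simeq>>\Co(\hK_{\WW})^{h\Z}@<\simeq<<\Co(\hK_R)^{h\Z}.
\end{CD}$$
The right vertical map is induced by $qs$ followed by base change to $R$. The lower maps are equivalences by \eqref{chain}. Read from right to left, the lower row is inverse to the base change $\Co(\hK)\to\Co(\hK_R)^{h\Z}$.

That base change has an evident left inverse: forget the fixed point structure and set $t=0$. So the lower row is homotopic to this left inverse. Its composite with the right vertical map is $qs\circ\mathrm{ev}$, which proves the claim.

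\subsection*{Step 3}
Regard $\hT$ and $\hM_E$ as spaces over $\Co(\hK)$ by means of $q$ and $qs$. Step 2 makes $e$ a map over $\Co(\hK)$. Then $es$ is an automorphism over $\Co(\hK)$ whose underlying map is homotopic to the identity. Replacing $e$ by $(es)^{-1}e$, we may assume that $es\simeq1$ over $\Co(\hK)$. This does not change the underlying homotopy class of $e$.

A homotopy $d_p\simeq\tau_p$ involves only the completion of a coalgebra. So Lemma \ref{square} and Corollary \ref{fracture} give
$$\fT_E\simeq\hT\times_{\Co(\hK)}\Co(\cK),\qquad
\fM_E\simeq\hM_E\times_{\Co(\hK)}\Co(\cK),$$
and $\fM_E\to\fT_E$ is the base change of $s$. Define $\rho$ as the base change of $e$. It is a retraction, and the square in the theorem is cartesian. The fiber of $\rho$ over $x$ is $\Omega_x\hM_E$, with monodromy given by conjugation. The statement about $\pi_0$ follows. \qed

\section{Proof of Theorem \ref{C}}

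Fix a prime. All that we use from \cite[Th.\ 1.3]{Ni} is the following. There is an action of $B\mathbb N$ on counital coalgebras in $\Sp_p$, and $1\in\mathbb N$ acts by a natural endomorphism whose underlying map of spectra is the Frobenius. We call this endomorphism $\varphi$ as well.

On the cocomplete category of connective coalgebras with invertible Frobenius, the action extends to $\TT=|B\mathbb N|$. The terminal object $S^0$ is a homotopy fixed point in a unique way. Taking colimits makes each $\Si_+Y$ a homotopy fixed point, naturally in $Y$. Passing to coaugmented objects, we get an action on $\cA_p$ and a functor
$$\Phi_p\colon\cS_p\to\cD_p:=(\cA_p)^{h\TT}.$$
Any $1$-connected homotopy fixed point has $\varphi\simeq1$, so it lies in $\cD_p$. Theorem \ref{C} will therefore follow from Theorem \ref{gluing} once we check its three hypotheses. Property (i) is clear. Property (ii) follows from Corollary \ref{postnikov}, since $\cD_p\to\cA_p$ detects limits. It remains to prove (iii).

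\subsection*{Step 1}
For $A\in\cA_p$ corresponding to $(Y,\psi)$, put $B(A)=\Si Y$. Let $i\colon B(A)\to L(A)$ be the cofiber of $\psi-1$. For $1$-connected $V\in\Sp_p$, Proposition \ref{classification} gives
$$\Map_{\cA_p}(A,\Si\Oi V)\simeq\Map(Y,\Oi V)^{h\Z}\simeq\Map(L(A),V).$$
Thus $L$ is left adjoint to $\Si\Oi$. The latter is $\TT$-equivariant for the trivial action on its source, so $L$ is equivariant too. If $P\in\cD_p$ lifts $A$, then $L(A)$ acquires a $\TT$-action, and
$$\Map_{\cD_p}(P,\Phi_p\Oi V)\simeq\Map(L(A)_{h\TT},V).$$
Let $j\colon A\to L(A)$ be the map of spectra which corepresents composition with the counit $\Si\Oi V\to V$. Property (iii) says that $A\to L(A)\to L(A)_{h\TT}$ is an equivalence.

Taking $V=\Sigma^nH\F_p$ and using the naturality of $g_0$, we find that $i_*=j_*g_0$ on mod $p$ homology. It is therefore enough to show that $i$ induces an equivalence $B(A)\to L(A)_{h\TT}$.

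\subsection*{Step 2}
The circle acts on the category of functors from $\cA_p$ to $1$-connected objects of $\Sp_p$, and $L$ is a homotopy fixed point. So $i$ extends to a map of homotopy fixed points
$$\alpha\colon L'\to L,$$
where $L'$ is induced from $B$. The underlying functor of $L'$ is the colimit over $\TT$ of the translates of $B$. That is, it is the cofiber of $\chi-1$, where $\chi=B(\varphi)$. Evaluation at $P$ is equivariant and preserves colimits, so $L'(A)\simeq\TT_+\wedge B(A)$ as a spectrum with $\TT$-action. It thus suffices to show that $\alpha$ is an equivalence.

Since $\alpha$ is a map under $B$, passing to cofibers and desuspending gives a natural endomorphism $\epsilon$ of $B$ with
$$(\psi-1)\epsilon\simeq\chi-1.$$
We must show that $\epsilon$ is an equivalence. Every class in $H^n(Y;\F_p)$ with $n\ge2$ is $\psi$-invariant, so it comes from a map $(Y,\psi)\to(K(\F_p,n),1)$. By naturality, $\epsilon$ acts on $H_n(Y;\F_p)$ by a scalar independent of $A$.

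To compute the scalar, note that $g(1\wedge\chi)\simeq(1\wedge\varphi)g$, because $g$ is natural. By \eqref{conjugate}, $\chi$ and $\psi$ are homotopic on each $B(A)$. Now let $Y$ be the $p$-complete $n$-sphere and let $\psi$ have degree $1+p$. On $\pi_nB(A)=\Z_p$ we get $p\epsilon=p$, so the scalar is $1$. Hence $\epsilon$ is an equivalence. \qed

\section{Proof of Theorem \ref{D}}

\subsection*{A twisted projective space}
Let $Y=K(\Z_p,2)$, and let $\psi$ be multiplication by $a=1+p^r$. Let $A\in\cA_p$ correspond to $(Y,\psi)$. By \eqref{conjugate}, its Frobenius is the identity on homology mod $p^r$.

Let $x\in H^2(\CP;\Z)$ be a generator. The map $g$ identifies the ring $H^*(A;\Z_p)\otimes W(k)$ with $xW(k)[x]$, and the generator of $\Z$ acts on the latter by $bx^n\mapsto\sigma(b)a^{-n}x^n$. Since $k$ is algebraically closed, there is a unit $c\in W(k)$ with $\sigma(c)=ac$. Taking invariants gives
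$$H^*(A;\Z_p)=w\Z_p[w],\qquad w=cx.$$

As $A$ has finite type, $A[1/p]$ is a coalgebra over $\Q_p$ whose dual is free on $w$. So $A[1/p]\simeq H\Q_p\wedge\Si\CP$ as coalgebras, with $w$ corresponding to $x$. Use the ordinary arithmetic square at $p$ to glue $A$ to $\Si\CP[1/p]$ along this equivalence. The result is a $1$-connected coalgebra $E$ of finite type with $H^*(E;\Z)=w\Z[w]$. Its Frobenius maps are as required in part (a).

Suppose that $E\simeq\Si X$ as spectra. For every prime $\ell$ we have $E_\ell\simeq(\Si\CP)_\ell$ as spectra; for $\ell=p$ this is the last statement of Proposition \ref{classification}. The Steenrod operations then show that a generator of $H^2(X;\Z)$ has nonzero $\ell^j$-th power mod $\ell$, for all $\ell$ and $j$. So all its powers are generators, and its classifying map $X\to\CP$ is a homology isomorphism.

We obtain an equivalence $h\colon E\to\Si\CP$, and necessarily $h^*x^n=\pm w^n$. The square $f$ of $(1\wedge h)g$ is then a $W$-linear self map of $W\wedge\Si\CP$ with $f^*x^n=\gamma^nx^n$, where $\gamma=c^2$.

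Apply $f$ to $K$-theory with coefficients in $W$, and let $\xi$ be the line bundle with first Chern class $x$. The element $f^*(\xi-1)$ of $W(k)[[\xi-1]]$ has Chern character
$$e^{\gamma x}-1=\sum_{j\ge1}\binom{\gamma}{j}(e^x-1)^j .$$
So $\binom\gamma j\in W(k)$ for all $j$.

On the other hand $\gamma\notin\Z_p$, since $\sigma(\gamma)=a^2\gamma$. So the valuations of $\gamma-i$, for $i\in\Z$, have a finite maximum $m$. The valuation of $\prod_{0\le i<p^{m+1}}(\gamma-i)$ is at most $p+\dots+p^m$, whereas that of $(p^{m+1})!$ is $1+p+\dots+p^m$. This contradiction proves part (a).

\subsection*{A family of finite complexes}
The example for part (b) rests on the fact that a homology class of a space is carried by a finite subcomplex. We first construct one finite complex for each odd prime.

\begin{lem}\label{complexes}
For each odd prime $\ell$ there is a finite connected complex $Y_\ell$, whose reduced homology is a finite $\ell$-group, and a class $b_\ell\in H_5(Y_\ell)$ with the following properties.
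\begin{enumerate}
\item $H_1(Y_\ell)=\Z/\ell^2$, $H_4(Y_\ell)=0$ and $H^{2\ell+2}(Y_\ell;\F_\ell)=0$. The operation $P^1$ is injective on $H^2(Y_\ell;\F_\ell)$.
\item If $w\in H^5(Y_\ell;\F_\ell)$ is nonzero and $P^1w=0$, then $w(b_\ell)\ne0$.
\item Let $Y_\ell\to T$ be a based map with $I^{\ell-2}\pi_4(T)=0$, where $I$ is the augmentation ideal of $\Z[\pi_1T]$. Then the image of $b_\ell$ in $H_5(T)$ is spherical.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\zeta=e^{2\pi i/\ell^2}$ act on $S^\infty$. In the integral group ring of $\langle\zeta\rangle$ put
$$s=\zeta-1,\qquad h=1+\zeta+\dots+\zeta^{\ell-1}.$$
Give $L=S^\infty/\langle\zeta\rangle$ and $L'=S^\infty/\langle\zeta^\ell\rangle$ their standard cell structures. The covering $L'\to L$ is cellular, and it maps each open cell of even dimension homeomorphically. Begin with the pushout of skeleta
$$L^{(4)}\cup_{L'^{(4)}}L'^{(2\ell)},$$
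which has one cell in each dimension up to $2\ell$. Call its $4$-cell $e$ and its $5$-cell $a$.

We compute with cellular chains in the universal cover. The $4$-skeleton of the cover is $3$-connected. So the $4$-cycles form the group $\pi_4(L^{(4)})$, and every $5$-cycle is spherical, also after further $5$-cells are attached. The module of $4$-cycles is generated by $se$, and $\partial a=hse$. Attach a $5$-cell $b$ with $\partial b=s^\ell e$, and then a $6$-cell with boundary $hb-s^{\ell-1}a$. Downstairs, $H_5$ is now $\Z/\ell\oplus\Z/\ell$ with basis $a,b$.

Since $h\equiv s^{\ell-1}$ mod $\ell$, the boundary of $a-b$ is $\ell$ times a $4$-cycle. So there is a map from the Moore space $M=S^4\cup_\ell e^5$ to our complex which takes the top cell to $a-b$. The element $\alpha_1\in\pi_{2\ell+1}(S^4)$ is a suspension and has order $\ell$. Hence there is a map $S^{2\ell+2}\to M$ whose projection to $S^5$ is $\alpha_1$. This map has some finite order $\ell^j$, so it extends over $S^{2\ell+2}\cup_{\ell^j}e^{2\ell+3}$. Cone off the composite of this extension with the map from $M$. Let $Y_\ell$ be the result, and put $b_\ell=b$.

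The homology groups in (1) can be read off from the cells. Restriction to $L'^{(2\ell)}$ shows that the generator of $H^2(Y_\ell;\F_\ell)$ has nonzero $\ell$-th power. Since $P^1$ detects $\alpha_1$, the equation $P^1w=0$ implies $w(a)=w(b)$, and this gives (2). In (3), the map extends over an additional $5$-cell $b'$ with $\partial b'=s^{\ell-2}\cdot se$. The chain $b-sb'$ is a cycle in the universal cover, and it projects to $b$.
\end{proof}

\begin{lem}\label{cover}
Let $X'\to X$ be a connected cyclic cover of degree $\ell^2$. Let $y\in H^2(X;\F_\ell)$ be the pullback of a generator of $H^2(\Z/\ell^2;\F_\ell)$, and let $K^n$ be the kernel of $H^n(X;\F_\ell)\to H^n(X';\F_\ell)$. If $H^{n-1}(X;\F_\ell)=0$, then $K^n=0$. If $y^3\ne0$, then $K^5\ne0$.
\end{lem}

\begin{proof}
Let $\Lambda=\F_\ell[s]/(s^{\ell^2})$ be the group ring, regarded as a local system on $X$. Pullback to $X'$ is induced by the inclusion $\F_\ell\subset\Lambda$ of the socle. The quotient $\Lambda/\F_\ell$ is an iterated extension of trivial modules, and the first assertion follows.

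Suppose $K^5=0$. For $2\le i\le\ell^2$ the module $\Lambda/s^i$ embeds in $\Lambda$, so the inclusion of its socle is injective on $H^5$. Hence each map $H^4(X;\Lambda/s^i)\to H^4(X;\Lambda/s^{i-1})$ is onto, and so is $H^4(X;\Lambda)\to H^4(X;\F_\ell)$. But $y$ comes from the extension
$$0\to\F_\ell\to\Lambda\overset s\to\Lambda\to\F_\ell\to0.$$
So $y$ annihilates $H^4(X;\F_\ell)$, and $y^3=0$.
\end{proof}

\subsection*{The connected spectrum}
Let $Y=\bigvee_\ell Y_\ell$, and let $\{\Z_NY\}$ be its Bousfield--Kan tower. Each $\Z_NY$ is nilpotent, and the groups $H_n(\Z_NY,Y)$ are pro-zero for each $n$ \cite[Ch.\ III, \S\S5--6]{BK}. Every $Y_\ell$ is a retract of $Y$, so both facts hold for the $Y_\ell$ with bounds independent of $\ell$. We draw two conclusions.

First, if $X_N=\bigvee_\ell\Z_NY_\ell$, then the groups $H_n(X_N,Y)$ are pro-zero. In particular $\Si Y\simeq\lim_N\Si X_N$. Second, by Lemma \ref{complexes}(3), there are integers $N(\ell)$ tending to infinity and classes $\beta_\ell\in\pi_5(\Z_{N(\ell)}Y_\ell)$ whose Hurewicz images are the images of the $b_\ell$.

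The homotopy groups of $\Z_NY_\ell$ are finite $\ell$-groups, because the reduced homology of $Y_\ell$ is one. For any family of finite abelian $\ell$-groups $G_\ell$, the quotient $\prod G_\ell/\bigoplus G_\ell$ is a rational vector space, and the connecting map is a natural isomorphism
\begin{equation}\label{ext}
\textstyle\prod G_\ell/\bigoplus G_\ell=\operatorname{Hom}(\Q,\prod G_\ell/\bigoplus G_\ell)\cong\operatorname{Ext}(\Q,\bigoplus G_\ell).
\end{equation}
For fixed $N$, almost all of the $\beta_\ell$ project to $\pi_5(\Z_NY_\ell)$. So they define an element of $\operatorname{Ext}(\Q,\pi_5X_N)$. By the Milnor sequence, this gives a homotopy class of maps $f_N\colon S^4_\Q\to X_N$ from the rational sphere.

These classes are compatible, so they lift to a map from $S^4_\Q$ to the tower $\{X_N\}$. The mapping cones $X'_N$ form a tower of based spaces. Define $E$ to be the cofiber of the induced map
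$$\Si S^4_\Q\to\lim_N\Si X_N\simeq\Si Y .$$
It is $0$-connected. The cofibers of $E\to\Si X'_N$ have pro-zero homology. By Lemma \ref{limits}, $E$ is therefore the limit of the $\Si X'_N$ as a coalgebra. Since $T_p$ is $p$-completion, it preserves this limit. So the homotopies of Lemma \ref{natural} pass to $E$, and $E$ satisfies condition (2) of Theorem \ref{A}.

\subsection*{Completion of the proof}
We have $H_1(E)=\bigoplus_\ell\Z/\ell^2$. For odd $\ell$, the map $\Si Y_\ell\to E$ is an isomorphism on mod $\ell$ homology. There is an extension
$$\textstyle0\to\bigoplus_\ell H_5(Y_\ell)\to H_5(E)\to\Q\to0 .$$
Under \eqref{ext} its class is $\pm(b_\ell)$. Indeed, this holds by construction after mapping to $H_5(X_N)$, and $H_5(Y)\to H_5(X_N)$ is split injective for large $N$. It follows that there is a class $z\in H_5(E)$ whose mod $\ell$ reduction is $b_\ell$ for every odd prime $\ell$.

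Suppose that $E\simeq\Si X$ for a CW complex $X$. The class $z$ is carried by a finite connected subcomplex $X_0$. As $H_1(X_0)$ is finitely generated, there is an odd prime $\ell$ for which
$$H_1(X_0)\to H_1(X)\to\Z/\ell^2$$
is zero. Then $X_0$ lifts to the corresponding cyclic cover of $X$. In the notation of Lemma \ref{cover}, every element of $K^5$ therefore vanishes on $z$.

The class $y$ is nonzero, because $\Z/\ell^2$ is a summand of $H_1(X)$. By Lemma \ref{complexes}(1), $y^\ell=P^1y\ne0$, and so $y^3\ne0$. Hence $K^5$ contains a nonzero class $w$. The class $P^1w$ lies in $K^{2\ell+3}$, which is zero because $H^{2\ell+2}(X;\F_\ell)=0$. Lemma \ref{complexes}(2) now gives $w(z)\ne0$. This contradiction proves part (b). \qed

\section{Loose Ends}

\subsection*{Connected spectra of finite type}
The spectrum of Theorem \ref{D}(b) has infinitely generated first homology, and the argument depends on this. We do not know whether Theorem \ref{A} holds for $0$-connected spectra of finite type.

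\subsection*{Truncated structures}
In the metastable range, Klein's theorem needs only the binary comultiplication. Theorem \ref{A} uses a full coalgebra structure even when $E$ is finite dimensional. It would be useful to know the least arity that suffices for a given dimension and connectivity.

\begin{thebibliography}{Ell}

\bibitem[AK]{AK} S.~T. Ahearn and N.~J. Kuhn, \emph{Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol. \textbf{2} (2002).

\bibitem[An]{An} B. Antieau, \emph{Spherical Witt vectors and integral models for spaces}, arXiv:2308.07288.

\bibitem[BB]{BB} T. Bachmann and R. Burklund, \emph{$\mathbb E_\infty$-coalgebras and $p$-adic homotopy theory}, arXiv:2402.15850.

\bibitem[BH]{BH} J.~R. Blomquist and J.~E. Harper, \emph{Suspension spectra and higher stabilization}, preprint, 2016.

\bibitem[BK]{BK} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. \textbf{304}, Springer, 1972.

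\bibitem[Go]{Go} T.~G. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. \textbf{7} (2003).

\bibitem[He]{He} G. Heuts, \emph{Goodwillie approximations to higher categories}, Mem. Amer. Math. Soc. \textbf{272} (2021); arXiv:1510.03304.

\bibitem[Ho]{Ho} G. Horel, \emph{Binomial rings and homotopy theory}, J. Reine Angew. Math. \textbf{813} (2024).

\bibitem[Kl]{Kl} J.~R. Klein, \emph{Moduli of suspension spectra}, Trans. Amer. Math. Soc. \textbf{357} (2005); arXiv:math/0210258.

\bibitem[KP]{KP} J.~R. Klein and J.~W. Peter, \emph{Fake wedges}, arXiv:1208.2290.

\bibitem[HA]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Ell]{Ell} J. Lurie, \emph{Elliptic cohomology II: Orientations}, 2018.

\bibitem[M1]{M1} M.~A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001).

\bibitem[M2]{M2} M.~A. Mandell, \emph{Cochains and homotopy type}, Publ. Math. IH\'ES \textbf{103} (2006).

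\bibitem[Ne]{Ne} M. Nervo, \emph{Metastable homotopy theory via Tate coalgebras}, arXiv:2609.31274.

\bibitem[Ni]{Ni} T. Nikolaus, \emph{The generalized Segal conjecture and the coalgebraic Frobenius}, arXiv:2611.33372.

\bibitem[NS]{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018).

\bibitem[Ri]{Ri} F. Riedel, \emph{On the deformation theory of $\mathbb E_\infty$-coalgebras}, arXiv:2303.12958.

\bibitem[Yu]{Yu} A. Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. \textbf{36} (2023); arXiv:1910.00999.

\end{thebibliography}
\end{document}
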